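\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand\themthm{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nor}{\mathrm{N}}
\newcommand{\Sym}{\mathrm{S}^2}
\newcommand{\Tan}{\mathrm{T}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\fre}{\mathfrak{e}}
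\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\frj}{\mathfrak{j}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frw}{\mathfrak{w}}
\newcommand{\frz}{\mathfrak{z}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\gs}{\frg_{\rm s}}
\newcommand{\gn}{\frg_{\rm n}}

\begin{document}

\title[Homogeneous spaces of finite volume]{Classification of pseudo-Riemannian homogeneous spaces of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected Lie group. We show that $G$ acts transitively, almost effectively and isometrically on a pseudo-Riemannian manifold $M$ of finite volume if and only if $G$ has a bi-invariant pseudo-Riemannian metric and a lattice. There is no restriction on the signature or on the Levi decomposition. We also determine the spaces and their metrics. A finite cover of $M$ is the quotient of some $G/\Gamma$, with $\Gamma$ a lattice, by a free action of a compact group. The metric is induced by a bi-invariant one, up to a tensor that comes from a Lie algebra of compact type. This extends Zeghib's classification of Lorentzian homogeneous spaces to all signatures. We deduce a criterion for the compactness of the isometry group, and we find the simply connected manifolds on which this group can be non-compact. The smallest have dimension twelve. The proofs rest on a decomposition theorem for symmetric bilinear forms with bounded adjoint orbit.
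\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The homogeneous case of Gromov's problem}

A compact manifold with an indefinite metric may have a non-compact isometry group. Gromov \cite{gromov} suggested that such manifolds are exceptional enough to be classified. The first case to consider is that of a transitive group, where it is natural to allow finite volume instead of compactness. In this article we reduce this case, in every signature, to Lie groups with bi-invariant metrics and their lattices.

\subsubsection{Bi-invariant metrics}

A Lie algebra is called \emph{quadratic} if it has an invariant scalar product, possibly indefinite. If the Lie algebra of $G$ is quadratic and $\Gamma$ is a lattice in $G$, then $G/\Gamma$ is a pseudo-Riemannian homogeneous space of finite volume.

A general space $G/H$ of finite volume departs from this model in two ways. The identity component of $H$ may be non-trivial, and even non-compact. Moreover, the metric need not lift to a bi-invariant tensor on $G$, as left-invariant metrics on compact groups already show. Both difficulties are most serious when a compact Levi factor acts non-trivially on the solvable radical.

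\subsubsection{Earlier work}

The Lorentzian homogeneous spaces of finite volume were classified by Zeghib \cite{zeghib}. The underlying theory of Lorentzian isometry groups is due to Zimmer \cite{zimmer86}, Gromov \cite{gromov}, Adams and Stuck \cite{AS}, and Zeghib. For solvable $G$ and any signature, Baues and Globke \cite{BG} proved that $H$ is a lattice and that the metric is bi-invariant.

The work closest to ours is that of Baues, Globke and Zeghib. In \cite{BGZ1} they show that the form induced on the Lie algebra is invariant under the radical and the non-compact simple factors. They classify the Lie algebras that can occur in index at most two, and show by examples that this description breaks down in index three. In \cite{BGZ2} they study abelian radicals and simply connected spaces, and they exclude the Euclidean groups of $\RR^n$ for $n\neq 1,3$. In \cite{BGZ3} they describe the general homogeneous problem as intractable, and solve it in the presence of a compatible complex structure.

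\subsection{Statement of the main results}

Our first result identifies the transitive groups. Simple connectivity is no restriction here, since any action lifts to the universal covering group.

\begin{mthm}\label{mthm:groups}
Let $G$ be a simply connected Lie group and $\ell\geq0$. The following are equivalent:
\begin{enumerate}
\item $G$ acts transitively, almost effectively and isometrically on a pseudo-Riemannian manifold of finite volume and index at most $\ell$.
\item $G$ has a bi-invariant pseudo-Riemannian metric of index at most $\ell$, and $G$ contains a lattice.
\end{enumerate}
The same holds for compact manifolds and uniform lattices.
\end{mthm}

To describe the spaces, choose a Levi decomposition $\frg=(\frk\times\frs)\ltimes\frr$ of the Lie algebra of $G$. Here $\frr$ is the radical, $\frk$ is compact semisimple, and $\frs$ is semisimple without compact factors. The ideals
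\[
\gs=\frs\ltimes\frr,\qquad
\frj=[\frg,\gs],\qquad
\frz=\{x\in\frg\mid [x,\gs]=0\},\qquad
\frw=\frj\cap\frz
\]
do not depend on this choice. The quotient $\frc=\frg/\frj$ is the largest quotient of $\frg$ of compact type.

We call an invariant scalar product $\beta$ on $\frg$ \emph{adapted} if it is positive semidefinite on $\frz$. Every quadratic Lie algebra has one. It is positive definite on any subspace $\frh\subseteq\frz$ with $\frh\cap\frj=0$ (Section \ref{sec:quadratic}). For such $\frh$, let $\beta_\frh$ be the form with kernel $\frh$ that agrees with $\beta$ on $\frh^\perp$. This is the analogue of a normal homogeneous Riemannian metric.

\begin{mthm}\label{mthm:metrics}
Let $M=G/H$ carry a finite invariant measure, where $G$ is connected and acts almost effectively. Then $M$ has an invariant pseudo-Riemannian metric if and only if $\frg$ is quadratic and $\frh\cap\frj=0$. In this case $\frh\subseteq\frz$, and the invariant metrics are given exactly by the forms
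\[
b=\beta_\frh+\delta ,
\]
where $\beta$ is an adapted invariant scalar product, $\delta$ is an $\Ad(H)$-invariant symmetric bilinear form on $\frg/(\frj+\frh)$, and $b$ is non-degenerate on $\frz/(\frw+\frh)$.
\end{mthm}

The global models are the following.

\begin{mthm}\label{mthm:models}
Let a simply connected Lie group $G$ act transitively, almost effectively and isometrically on a pseudo-Riemannian manifold $M$ of finite volume. Then there are a lattice $\Gamma$ in $G$, a compact connected subgroup $F$ of $\Nor_G(\Gamma)/\Gamma$, and a finite $G$-equivariant covering
\[
(G/\Gamma)/F\longrightarrow M .
\]
The lattice is uniform if and only if $M$ is compact.

Conversely, let $\frg$ be quadratic, $\Gamma$ a lattice in $G$, and $F$ a compact connected subgroup of $\Nor_G(\Gamma)/\Gamma$ whose Lie algebra meets $\frj$ trivially. Then $(G/\Gamma)/F$ has invariant pseudo-Riemannian metrics of finite volume.
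\end{mthm}

Theorems \ref{mthm:groups} to \ref{mthm:models} classify the homogeneous spaces of finite volume in terms of quadratic Lie groups and their lattices. We do not attempt to list these groups. By Theorem \ref{mthm:groups}, all of them are needed. Lists of quadratic Lie algebras are available in index one \cite{medina}, two \cite{BK} and three \cite{KO}.

\begin{example*}
For $n\geq3$ let $\frg=\so_n\ltimes(\RR^n\oplus\so_n^*)$, where $[v,w](x)=\langle xv,w\rangle$ for $v,w\in\RR^n$ and $x\in\so_n$. The Euclidean product of $\RR^n$ and the pairing of $\so_n$ with $\so_n^*$ define an invariant scalar product $\beta$. The ideal $\frj$ is the radical, which is free two-step nilpotent, and $\frz=\frw=\so_n^*$. A lattice $\Gamma$ in the radical of $G$ is a uniform lattice in $G$. For \emph{every} symmetric bilinear form $\delta$ on $\frc=\so_n$, the form $\beta+\delta$ defines an invariant metric on $G/\Gamma$. So the term $\delta$ cannot be avoided, even if $\frg$ has no compact direct factor.
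\end{example*}

These theorems come from an algebraic result. We say that a symmetric bilinear form on $\frg$ is \emph{bounded} if its orbit under the adjoint group is bounded. Isometric actions on manifolds of finite volume induce bounded forms.

\begin{mthm}\label{mthm:bounded}
A symmetric bilinear form on a real Lie algebra $\frg$ is bounded if and only if it is the sum of an invariant form and a form pulled back from $\frc=\frg/\frj$.
\end{mthm}

The main step is a classification of the skew pairings of \cite{BGZ1}, which was known for $\so_3$. We obtain it for all Lie algebras of compact type by viewing these pairings as Killing fields on a compact group.

\medskip

In Section \ref{sec:isometry} we decide when the full isometry group is compact. There are two sources of non-compactness: the ideal $\frj$, and an arithmetic group.

\begin{mthm}\label{mthm:compactness}
Let $M$ be a pseudo-Riemannian homogeneous space of finite volume, $G=\Iso(M)^\circ$, and $b$ the form induced on $\frg$ at a point of $M$.
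\begin{enumerate}
\item $G$ is compact if and only if $\frj=0$. In this case $M$ is compact.
\item Suppose that $G$ is compact. Write $\frg=\frk\times\frt$, and let $\Lambda\subset\frt$ be the unit lattice of the connected center of $G$. Then the adjoint action $\theta:\Iso(M)\to\GL(\Lambda)$ has compact kernel. Its image has finite index in the arithmetic group
\[
\Delta=\{A\in\GL(\Lambda)\mid k\times A\text{ preserves $b$ for some }k\in\Aut(\frk)\}.
\]
\end{enumerate}
In particular, $\Iso(M)$ is compact if and only if $\frj=0$ and $\Delta$ is finite.
\end{mthm}

Simply connected examples with non-compact isometry group were constructed in \cite{BGZ1,BGZ2}, starting with one of dimension $18$. A mild extension of that construction yields all the underlying manifolds.

\begin{mcor}\label{mcor:simply}
Let $M$ be a simply connected pseudo-Riemannian homogeneous space of finite volume. Then the Lie algebra of $\Iso(M)$ is
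\[
(\frk_1\ltimes\frk_1^*)\times\frc_0,
\]
with $\frk_1$ compact semisimple and $\frc_0$ of compact type, and $\Iso(M)$ is compact if and only if $\frk_1=0$.

A simply connected manifold carries a homogeneous metric of finite volume with non-compact isometry group if and only if it is diffeomorphic to $K_1\times(K_0/L)$, where $K_0$ and $K_1$ are simply connected compact Lie groups, $L\subseteq K_0$ is closed and connected, and
\[
\operatorname{rank}\bigl(\Nor_{K_0}(L)/L\bigr)\geq\dim K_1>0 .
\]
The smallest dimension is $12$, and it is attained by $S^3\times S^3\times S^3\times S^3$.
\end{mcor}

\subsection{A remark on non-transitive actions}

Theorem \ref{mthm:bounded} does not involve a transitive action. It therefore also restricts the groups acting on inhomogeneous manifolds.

\begin{mcor}\label{mcor:orbits}
Let a connected Lie group $G$ act almost effectively and isometrically on a pseudo-Riemannian manifold of finite volume and index $\ell$. If some orbit of maximal dimension is non-degenerate, then $G$ has a bi-invariant metric of index at most $\ell$.
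\end{mcor}

The hypothesis on the orbit is needed. The Heisenberg algebra is not quadratic, but the Heisenberg group acts with lightlike orbits on the compact Lorentzian quotients of oscillator groups.

\subsection*{Notations and conventions}

Manifolds are connected, and so are simply connected groups. Lie algebras are real and of finite dimension. A \emph{scalar product} is a non-degenerate symmetric bilinear form. Its \emph{index} is the largest dimension of a totally isotropic subspace.

A Lie algebra is of \emph{compact type} if it has a positive definite invariant scalar product. It is then the product of its center and a compact semisimple ideal. We regard $\Sym\frc^*$ as the space of symmetric bilinear forms on $\frg$ whose kernel contains $\frj$.

An action is \emph{almost effective} if its kernel is discrete. For $G/H$ this means that $\frh$ contains no non-zero ideal of $\frg$. We write $G^\circ$ for the identity component and $\Nor_G(H)$ for the normalizer.

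\section{Quadratic Lie algebras and quotients of compact type}\label{sec:quadratic}

This section contains the linear algebra of the ideals $\frj$, $\frz$ and $\frw$.

\subsection{The largest quotient of compact type}

\begin{lem}\label{lem:quotient}
The Lie algebra $\frc=\frg/\frj$ is of compact type. Every homomorphism from $\frg$ to a Lie algebra of compact type vanishes on $\frs$ and on $\frj$.
\end{lem}
\begin{proof}
The ideal $\gs/\frj$ is central in $\frc$, with quotient $\frk$. Hence $\frc\cong\frk\times(\gs/\frj)$.

Subalgebras inherit the property of being of compact type, so we may assume that the given homomorphism is onto. It kills $\frs$, which has no non-zero quotient of compact type. It maps $\frr$ to a solvable ideal, hence into the center. So it kills $[\frg,\gs]$.
\end{proof}

\subsection{Splitting off the compact factors}

\begin{lem}\label{lem:splitting}
Let $\beta$ be an invariant scalar product on $\frg$.
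\begin{enumerate}
\item $\frz=\frj^\perp$. The ideal $\frw$ is abelian, it is the kernel of $\beta|_\frz$, and $\frw^\perp=\frj+\frz$.
\item There is an orthogonal decomposition into ideals $\frg=\frq\times\frc_0$ such that $\frc_0$ is of compact type, $\frj\subseteq\frq$ and $\frz=\frw\times\frc_0$.
\item The affine space $\beta+\Sym\frc^*$ contains an adapted invariant scalar product.
\end{enumerate}
\end{lem}
\begin{proof}
An element $x$ is orthogonal to $[\frg,\gs]$ if and only if $[\gs,x]$ is orthogonal to $\frg$. This proves $\frz=\frj^\perp$. The rest of (1) follows, using $[\frz,\frj]\subseteq[\frz,\gs]=0$.

By (1), the $\frg$-module $\frz$ is dual to $\frc$, so it is completely reducible. Let $\frc_0$ be an ideal of $\frg$ complementary to $\frw$ in $\frz$. It is non-degenerate, and $\frq=\frc_0^\perp$ is a complementary ideal that contains $\frj$. Thus $\frc_0$ is a quotient of $\frc$ and has compact type.

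For (3), keep $\beta$ on $\frq$ and replace it on $\frc_0$ by a positive definite invariant scalar product.
\end{proof}

\subsection{Perturbations of an invariant scalar product}

\begin{lem}\label{lem:perturb}
Let $\beta$ and $\frq$ be as in Lemma \ref{lem:splitting}. Let $b\in\beta+\Sym\frc^*$, and let $\frh$ be a subspace of the kernel of $b$.
\begin{enumerate}
\item $\frh\subseteq\frz$ and $\frh\cap\frj=0$.
\item $b$ induces a form on $\frz/(\frw+\frh)$, and there is a linear isometry
\[
(\frg/\frh,\,b)\;\cong\;(\frq,\,\beta)\,\oplus\,\bigl(\frz/(\frw+\frh),\,b\bigr).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in\frj$ we have $b(y,\cdot)=\beta(y,\cdot)$. Hence $\frj$ meets $\ker b$ trivially, and the $b$-orthogonal space of $\frj$ is $\frz$. This gives (1).

It also shows that $\frw$ embeds in $\frg/\frh$ as a totally isotropic subspace that meets the kernel trivially. Its orthogonal space is $(\frj+\frz)/\frh$. Therefore $\frg/\frh$ is the orthogonal sum of a split form of dimension $2\dim\frw$ and of
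\[
(\frj+\frz)/(\frw+\frh)\;=\;\frj/\frw\,\oplus\,\frz/(\frw+\frh).
\]
This last sum is orthogonal as well. In the same way, $(\frq,\beta)$ is the orthogonal sum of a split form of dimension $2\dim\frw$ and of $\frj/\frw$.
\end{proof}

\begin{lem}\label{lem:normal}
Let $\beta$ be adapted. Let $H\subseteq G$ be a closed subgroup with $\frh\subseteq\frz$ and $\frh\cap\frj=0$. Then $\beta$ is positive definite on $\frh$. The form $\beta_\frh$ lies in $\beta+\Sym\frc^*$ and defines an invariant metric on $G/H$.
\end{lem}
\begin{proof}
The form $\beta|_\frz$ is positive semidefinite with kernel $\frw$, and $\frh\cap\frw=0$. So $\beta$ is positive definite on $\frh$. The orthogonal projection $P:\frg\to\frh$ commutes with $\Ad(H)$ and vanishes on $\frj$. The claims follow from $\beta_\frh(x,y)=\beta(x,y)-\beta(Px,Py)$.
\end{proof}

\section{Dynamics arising from a finite invariant measure}

The two lemmas of this section are standard forms of Furstenberg's lemma \cite[Section 3.2]{zimmer}. We include the short proofs.

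\subsection{Linear and projective actions}

\begin{lem}\label{lem:linear}
Let $G\subseteq\GL(V)$ preserve a Borel probability measure $\mu$ on $V$. Then every vector in the support of $\mu$ has a bounded orbit.
\end{lem}
\begin{proof}
We may assume that the support spans $V$. Suppose that $g_n\in G$ and $\|g_n\|\to\infty$. After passing to a subsequence, $g_n/\|g_n\|$ converges to an endomorphism $A\neq0$. Then $\mu(\ker A)<1$, so there is a compact set $E$ with $\mu(E)>\mu(\ker A)$. For $v\notin\ker A$ we have $\|g_nv\|\to\infty$. By Fatou's lemma,
\[
\mu(E)=\limsup_n\mu(g_n^{-1}E)\leq\mu(\ker A),
\]
a contradiction.
\end{proof}

\begin{lem}\label{lem:unipotent}
Let a unipotent one-parameter subgroup of $\GL(V)$ preserve a finite Borel measure on a Grassmannian of $V$. Then it fixes every point of the support.
\end{lem}
\begin{proof}
In Pl\"ucker coordinates each orbit is a polynomial curve, so it converges to a fixed point as $t\to\infty$. By Poincar\'e recurrence, almost every point is equal to this limit. Finally, the set of fixed points is closed.
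\end{proof}

\subsection{The forms induced by an isometric action}

Let a connected Lie group $G$ act isometrically on $(M,\g)$. For $x\in\frg$ let $x_p$ be the value at $p$ of the corresponding Killing field, and put
\[
b_p(x,y)=\g_p(x_p,y_p).
\]
If the orbit of $p$ is non-degenerate, then the kernel of $b_p$ is the Lie algebra $\frg_p$ of the stabilizer. The use of these forms goes back to Zimmer \cite{zimmer86}. The next statement is also contained in \cite[Section 3]{BGZ3}.

\begin{prop}\label{prop:gauss}
If $M$ has finite volume, then $b_p$ is bounded for every $p\in M$.
\end{prop}
\begin{proof}
The map $p\mapsto b_p$ is continuous and equivariant. It sends the volume to a finite invariant measure on $\Sym\frg^*$ whose support contains every $b_p$. Apply Lemma \ref{lem:linear}.
\end{proof}

\section{Bounded symmetric bilinear forms}

\subsection{Skew pairings}

We use the following classical theorem of \'E.~Cartan \cite[Chapter V, Theorem 4.1]{helgason}: \emph{on a compact connected semisimple Lie group with a bi-invariant Riemannian metric, every Killing field is the sum of a left-invariant and a right-invariant vector field.}

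\begin{lem}\label{lem:skew}
Let $\frd$ be a Lie algebra of compact type. Let $U$ be a finite-dimensional $\frd$-module with an invariant Euclidean product and without non-zero invariant vectors. If a linear map $\varphi:\frd\to U$ satisfies $x\cdot\varphi(x)=0$ for all $x\in\frd$, then
\[
x\cdot\varphi(y)=\varphi([x,y])\qquad\text{for all }x,y\in\frd .
\]
\end{lem}
\begin{proof}
Polarization gives $x\cdot\varphi(y)=-y\cdot\varphi(x)$. If $a$ is central in $\frd$, then
\[
a\cdot a\cdot\varphi(y)=-y\cdot a\cdot\varphi(a)=0 .
\]
Since $a$ acts by a skew map, $a\cdot\varphi(y)=0$. Hence $y\cdot\varphi(a)=0$ for all $y$, so $\varphi(a)=0$. This proves the claim if $x$ or $y$ is central. It also allows us to replace $\frd$ by $[\frd,\frd]$, and $U$ by the submodule annihilated by the center. Thus we assume that $\frd$ is semisimple.

Let $K$ be the simply connected compact group with Lie algebra $\frd$, and let $\kappa$ be a bi-invariant Riemannian metric on $K$. Fix $u\in U$. In the left trivialization $\Tan K=K\times\frd$, define a one-form by
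\[
\alpha(k,y)=\langle k\cdot\varphi(y),u\rangle .
\]
The geodesics of $K$ are the curves $k\exp(ty)$. Since $\exp(ty)$ fixes $\varphi(y)$, the value of $\alpha$ on the velocity of a geodesic is constant. So $\alpha$ is dual to a Killing field. By Cartan's theorem there are $\eta,\xi\in\frd$ such that
\[
\langle k\cdot\varphi(y),u\rangle=\kappa(y,\eta)+\kappa(\Ad(k)y,\xi)\qquad\text{for all }k\in K,\ y\in\frd .
\]
Neither $U$ nor $\frd$ has non-zero invariant vectors, so integration over $K$ gives $\eta=0$. Comparing the resulting identity at $(k,y)$ and at $(e,\Ad(k)y)$, we find
\[
\langle k\cdot\varphi(y),u\rangle=\langle\varphi(\Ad(k)y),u\rangle .
\]
As $u$ was arbitrary, $\varphi$ is $K$-equivariant.
\end{proof}

\subsection{The decomposition theorem}

The action of $\frg$ on $\Sym\frg^*$ is given by
\[
(x\cdot b)(y,z)=-b([x,y],z)-b(y,[x,z]).
\]
For every symmetric form $b$, the six terms of the following sum cancel in pairs:
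\begin{equation}\label{eq:cyclic}
(x\cdot b)(y,z)+(y\cdot b)(z,x)+(z\cdot b)(x,y)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mthm:bounded}]
Invariant forms are bounded. Forms on $\frc$ are bounded because $\frc$ has compact type.

For the converse, let $\mathcal B\subseteq\Sym\frg^*$ be the submodule of all bounded forms. The adjoint group acts on $\mathcal B$ through a group with compact closure, so it preserves a Euclidean product. Hence
\[
\mathcal B=\mathcal B^{\frg}\oplus\mathcal B_1,\qquad \mathcal B_1=\frg\cdot\mathcal B ,
\]
where $\mathcal B^\frg$ consists of the invariant forms. We have to show that $\frj$ lies in the kernel of every $\delta\in\mathcal B_1$. Let $\frm$ be the kernel of the representation of $\frg$ on $\mathcal B$. The quotient $\frd=\frg/\frm$ has compact type.

\smallskip\emph{Step 1. Every $\delta\in\mathcal B_1$ vanishes on $\frm\times\frm$.}
For $b\in\mathcal B$, $x\in\frg$ and $m,m'\in\frm$, equation \eqref{eq:cyclic} reads $(x\cdot b)(m,m')=0$. The forms $x\cdot b$ span $\mathcal B_1$.

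\smallskip\emph{Step 2. The kernel of every $\delta\in\mathcal B_1$ contains $[\frg,\frm]$.}
Fix $m\in\frm$. By Step 1, there is a well-defined linear map
\[
\varphi:\frd\to\mathcal B_1^*,\qquad \varphi(y)(\delta)=\delta(m,y).
\]
The dual module $\mathcal B_1^*$ has an invariant Euclidean product and no non-zero invariant vectors. For $x,y\in\frg$,
\begin{equation}\label{eq:defect}
\bigl(x\cdot\varphi(y)\bigr)(\delta)=-(x\cdot\delta)(m,y)=\delta([x,m],y)+\varphi([x,y])(\delta).
\end{equation}
Since $m\cdot\delta=0$, equation \eqref{eq:cyclic} for the triple $x,x,m$ gives $(x\cdot\delta)(m,x)=0$. Thus $x\cdot\varphi(x)=0$. By Lemma \ref{lem:skew}, $x\cdot\varphi(y)=\varphi([x,y])$. Now \eqref{eq:defect} shows that $\delta([x,m],y)=0$.

\smallskip\emph{Step 3. The ideal $\frm$ contains $\gs$.}
By Lemma \ref{lem:quotient}, $\frm$ contains $\frs$ and $[\frg,\frr]$. For $r\in\frr$ it follows that $\ad(r)^2\frg\subseteq[\frg,\frm]$. So $r$ acts nilpotently on $\frg/[\frg,\frm]$, and by Step 2 it acts nilpotently on $\mathcal B_1$. It also acts by a skew map of a Euclidean space. Hence it acts trivially, and $r\in\frm$.

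\smallskip
By Step 3, $\frj=[\frg,\gs]\subseteq[\frg,\frm]$. Step 2 now finishes the proof.
\end{proof}

\begin{remark}
By \cite[Theorem A]{BGZ1}, a nil-invariant symmetric form is invariant under $\gs$, and hence bounded. So Theorem \ref{mthm:bounded} also describes the nil-invariant forms studied in \cite{BG,BGZ1,BGZ2}.
\end{remark}

\subsection{Effective forms}

The invariant summand in Theorem \ref{mthm:bounded} is not unique. We use this freedom to make it non-degenerate.

\begin{cor}\label{cor:effective}
Let $b$ be a bounded form whose kernel contains no non-zero ideal of $\frg$. Then $b\in\beta+\Sym\frc^*$ for an adapted invariant scalar product $\beta$. In particular, $\frg$ is quadratic. Moreover, $\beta$ has no more negative squares than $b$.
\end{cor}
\begin{proof}
By Theorem \ref{mthm:bounded}, $b\in\beta_1+\Sym\frc^*$ for an invariant form $\beta_1$. The kernel $\fri$ of $\beta_1$ is an ideal. The ideal $\fri\cap\frj$ lies in the kernel of $b$, so it is zero.

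Let $\kappa\in\Sym\frc^*$ be invariant and positive definite on $\frc$. Then $\kappa$ is positive definite on $\fri$. In a basis of $\frg$ that extends a basis of $\fri$, we get
\[
\det(\beta_1+t\kappa)=t^{\dim\fri}\bigl(c+O(t)\bigr),\qquad c\neq0 .
\]
Thus $\beta_1+t\kappa$ is an invariant scalar product for small $t\neq0$. Lemma \ref{lem:splitting}(3) then provides $\beta$.

Decompose $\frg=\frq\times\frc_0$ with respect to $\beta$. Since $\beta$ is positive definite on $\frc_0$, it has as many negative squares as $\beta|_\frq$. The last claim therefore follows from Lemma \ref{lem:perturb}(2).
\end{proof}

\section{Application to isometric actions of finite volume}

\subsection{Stabilizers and invariant metrics}

\begin{prop}\label{prop:centralize}
Let $G$ be connected with quadratic Lie algebra, and let $M=G/H$ carry a finite invariant measure. If $\frh\cap\frj=0$, then $\frh\subseteq\frz$.
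\end{prop}
\begin{proof}
Since $\frj$ is an ideal, $\frg_p\cap\frj=0$ for all $p\in M$. The map $p\mapsto\frg_p$ sends the measure to a finite invariant measure $\nu$ on a Grassmannian of $\frg$. The support of $\nu$ contains every $\frg_p$.

Let $\frn$ be the nilradical of $\frg$. As $[\frg,\frr]\subseteq\frn$, the subspace $\gn=\frs+\frn$ is an ideal. It is generated by elements $x$ for which $\ad(x)$ is nilpotent on $\frg$. By Lemma \ref{lem:unipotent}, $\gn$ normalizes each $\frg_p$. Hence
\[
[\gn,\frg_p]\subseteq\frg_p\cap\frj=0 .
\]
So $\nu$ is supported on the Grassmannian of the centralizer $\fre$ of $\gn$.

With respect to an invariant scalar product, $\fre=[\frg,\gn]^\perp$. Thus $\fre$ is dual to the module $\frg/[\frg,\gn]$. For $r\in\frr$ we have $\ad(r)^2\frg\subseteq[\frg,\frn]$, so $r$ acts nilpotently on $\fre$. Lemma \ref{lem:unipotent}, now applied to $\fre$, shows that $\frr$ normalizes $\frh$. Therefore $[\gs,\frh]\subseteq\frh\cap\frj=0$.
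\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:metrics}]
If $\frg$ is quadratic and $\frh\cap\frj=0$, then $\frh\subseteq\frz$ by Proposition \ref{prop:centralize}. Lemma \ref{lem:normal} then gives an invariant metric.

Conversely, let $\g$ be an invariant metric. Invariant measures on $G/H$ are proportional, so $\g$ has finite volume. The form $b$ induced at the base point is bounded by Proposition \ref{prop:gauss}. Its kernel $\frh$ contains no non-zero ideal. By Corollary \ref{cor:effective}, $\frg$ is quadratic and $b\in\beta+\Sym\frc^*$ with $\beta$ adapted. Lemma \ref{lem:perturb}(1) gives $\frh\cap\frj=0$ and $\frh\subseteq\frz$. By Lemma \ref{lem:normal}, the form $\delta=b-\beta_\frh$ is $\Ad(H)$-invariant and has $\frj+\frh$ in its kernel.

Finally, for any adapted $\beta$ and any such $\delta$, the form $\beta_\frh+\delta$ descends to an $\Ad(H)$-invariant form on $\frg/\frh$. By Lemma \ref{lem:perturb}(2), it is non-degenerate there if and only if it is non-degenerate on $\frz/(\frw+\frh)$.
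\end{proof}

\begin{remark}
In the splitting $\frg=\frq\times\frc_0$, we have $\frh\subseteq\frw\times\frc_0$ and $\frh\cap\frw=0$. So $\frh$ is the graph of a homomorphism from a subalgebra of $\frc_0$ to the abelian ideal $\frw$ of $\frq$. The universal cover of $M$ is thus a twisted product, like the Lorentzian spaces in \cite{zeghib}.
\end{remark}

\subsection{Construction of the lattice}

\begin{prop}\label{prop:lattice}
Let $G$ be simply connected, and let $H$ be a closed subgroup with $\frh\cap\frj=0$. Then $H$ has an open subgroup $H'$ of finite index that contains a discrete normal subgroup $\Gamma$ such that $H'/\Gamma$ is compact and connected.
\end{prop}
\begin{proof}
The projection $\frg\to\frc$ integrates to a homomorphism $\pi:G\to K\times\RR^m$, where $K$ is compact semisimple. Its differential is injective on $\frh$. Let $D$ be the closure of the projection of $\pi(H)$ to $K$, and put
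\[
E=D^\circ\times\RR^m,\qquad H'=H\cap\pi^{-1}(E).
\]
Then $H'$ is open and of finite index in $H$, and its projection to $K$ is dense in $D^\circ$.

The subalgebra $\frf=\mathrm d\pi(\frh)$ is normalized by $\pi(H')$, hence by $E$. So $\frf$ is an ideal in the Lie algebra of $E$, which has compact type. We can therefore write $\frf=\frf_1\times\fra$, where $\frf_1$ is a semisimple ideal and $\fra$ is central.

The group $E/[E,E]$ is the product of a torus and $\RR^m$, and $\fra$ embeds in its Lie algebra. The differentials of its characters span the dual of this Lie algebra. Hence there are $d=\dim\fra$ characters $E\to S^1$ whose differentials are independent on $\fra$. Together with the adjoint action on $\frf_1$, they define a homomorphism
\[
\varrho:E\longrightarrow F=\Inn(\frf_1)\times(S^1)^d .
\]
The group $F$ is compact and connected, and $\mathrm d\varrho$ maps $\frf$ isomorphically onto its Lie algebra.

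Thus $\varrho\circ\pi:H'\to F$ is a homomorphism of Lie groups with bijective differential. It is surjective and open, and its kernel $\Gamma$ is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mthm:models}]
Write $M=G/H$. By Theorem \ref{mthm:metrics}, $\frh\cap\frj=0$. Take $H'$ and $\Gamma$ from Proposition \ref{prop:lattice}, and put $F=H'/\Gamma$. Then $G/H'=(G/\Gamma)/F$ is a finite cover of $M$, and $G/\Gamma\to G/H'$ is a principal $F$-bundle. The volume of $G/H'$ and the Haar measure on the fibers combine to a finite invariant measure on $G/\Gamma$. So $\Gamma$ is a lattice. It is uniform if and only if $M$ is compact.

For the converse, let $H$ be the preimage of $F$ in $\Nor_G(\Gamma)$. It is closed, and $G/H$ inherits a finite invariant measure from $G/\Gamma$. Proposition \ref{prop:centralize} and Lemma \ref{lem:normal} provide the metrics.
\end{proof}

\subsection{The acting groups}

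\begin{proof}[Proof of Theorem \ref{mthm:groups}]
Assume (1). After a change of sign, the metric has at most $\ell$ negative squares. By Proposition \ref{prop:gauss} and Corollary \ref{cor:effective}, $\frg$ has an invariant scalar product with at most $\ell$ negative squares. Theorem \ref{mthm:models} provides the lattice, which is uniform if the manifold is compact.

Assume (2), and let $\Gamma$ be a lattice. The bi-invariant metric descends to $G/\Gamma$, where it has finite volume, and the action has discrete kernel.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mcor:orbits}]
Let $O=G\cdot p$ be a non-degenerate orbit of maximal dimension, so that $\ker b_p=\frg_p$. We claim that $\frg_p$ contains no non-zero ideal. Let $x$ belong to an ideal contained in $\frg_p$. The Killing field of $x$ vanishes along $O$. Its linear part $A$ at $p$ is therefore zero on $\Tan_pO$. Being skew, $A$ has its image in $(\Tan_pO)^\perp$.

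Choose $y_1,\dots,y_k\in\frg$ whose values form a basis of $\Tan_pO$. Since $k$ is the maximal orbit dimension, $x_q=\sum_i f_i(q)(y_i)_q$ for $q$ near $p$, with smooth functions $f_i$ that vanish at $p$. Differentiating at $p$ shows that the image of $A$ lies in $\Tan_pO$. Hence $A=0$. A Killing field with vanishing $1$-jet is zero, so $x=0$.

Normalize the sign of the metric so that it has $\ell$ negative squares. Then $b_p$ has at most $\ell$ negative squares, and Proposition \ref{prop:gauss} and Corollary \ref{cor:effective} apply.
\end{proof}

\section{Compact and non-compact isometry groups}\label{sec:isometry}

We use two standard facts. A Riemannian homogeneous space of finite volume is compact. If $M$ is compact, then a closed subgroup of $\Iso(M)$ that preserves a Riemannian metric is compact.

\subsection{The compactness criterion}

\begin{proof}[Proof of Theorem \ref{mthm:compactness}]
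Write $M=G/H$, where $H$ is the stabilizer of the given point $p$.

(1) If $G$ is compact, then $\frj=0$ by Lemma \ref{lem:quotient}. If $\frj=0$, then $\Ad(G)$ preserves a Euclidean product on $\frg$. So $M$ has a $G$-invariant Riemannian metric, necessarily of finite volume. Hence $M$ and $G$ are compact.

(2) We have $\Iso(M)=G\cdot\Iso(M)_p$ and $G\subseteq\ker\theta$. The stabilizer $\Iso(M)_p$ acts on $\frg$ by elements of $\Aut(\frk)\times\GL(\Lambda)$ that preserve $b$. So the image of $\theta$ lies in $\Delta$. The stabilizer of $p$ in $\ker\theta$ acts on $\Tan_pM=\frg/\frh$ through a subgroup of the compact group $\Aut(\frk)$. Hence $\ker\theta$ preserves a Riemannian metric, and it is compact.

Let $\mathcal A$ be the group of pairs $(k,A)\in\Aut(\frk)\times\GL(\Lambda)$ that preserve $b$. It projects onto $\Delta$. Write $G=(K\times T)/Z$, where $K$ is simply connected, $T=\frt/\Lambda$, and $Z$ is finite and central. The group $K\times T$ has only finitely many central subgroups of order $|Z|$. So a subgroup $\mathcal A'$ of finite index in $\mathcal A$ preserves $Z$ and acts on $G$.

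The compact group $N=\{n\in G\mid\Ad(n)\text{ preserves }b\}$ contains $H$. It normalizes $H^\circ$, because $\frh=\ker b$. Both $N$ and $H^\circ$ are preserved by $\mathcal A'$. A compact Lie group has only finitely many conjugacy classes of subgroups of a given finite order. Apply this to the subgroup $H/H^\circ$ of $N/H^\circ$. It follows that for all $\alpha=(k,A)$ in a subgroup of finite index in $\mathcal A'$, there is $n\in N$ with $\alpha(H)=nHn^{-1}$. The automorphism $g\mapsto n^{-1}\alpha(g)n$ then preserves both $H$ and $b$. It induces an isometry $f$ of $M$ with $\theta(f)=A$. Thus the image of $\theta$ has finite index in $\Delta$.

It remains to see that $\Delta$ is arithmetic. The stabilizer of $b$ in $\Aut(\frk)\times\GL(\frt)$ is a real algebraic group. Its projection $P$ to $\GL(\frt)$ has finite index in the group $\overline P$ of real points of its Zariski closure. So $\Delta=P\cap\GL(\Lambda)$ has finite index in $\overline P\cap\GL(\Lambda)$. The Zariski closure $\mathbf D$ of $\Delta$ is defined over $\mathbb Q$, and
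\[
\Delta\subseteq\mathbf D(\ZZ)\subseteq\overline P\cap\GL(\Lambda).
\]
Hence $\Delta$ has finite index in $\mathbf D(\ZZ)$.
\end{proof}

\subsection{Simply connected spaces}

Recall that if $H\subseteq Z\subseteq G$ are closed subgroups and $G/H$ has a finite invariant measure, then so do $G/Z$ and $Z/H$; see \cite[Lemma 1.6]{raghunathan}.

\begin{proof}[Proof of Corollary \ref{mcor:simply}]
\emph{The Lie algebra.}
Let $G$ be the universal cover of $\Iso(M)^\circ$, and write $M=G/H$. The group $H$ is connected. By Theorem \ref{mthm:metrics}, it lies in the closed connected normal subgroup $Z$ with Lie algebra $\frz$. The simply connected group $G/Z$ has finite Haar measure, so it is compact and semisimple. Let $\frk_1=\frg/\frz$ be its Lie algebra.

Lemma \ref{lem:quotient} gives $\frj\subseteq\frz$, that is, $\frj=\frw$. By Lemma \ref{lem:splitting}, $\frq/\frw\cong\frk_1$, and $\frw$ is an abelian ideal dual to $\frk_1$. By Levi's theorem, $\frq=\frk_1\ltimes\frk_1^*$. Putting $V=\frj=\frk_1^*$, we obtain
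\[
G=(K_1\ltimes V)\times K_0\times\RR^m,\qquad Z=K_0\times W,\qquad W=V\times\RR^m ,
\]
where $K_0$ and $K_1$ are simply connected compact groups.

\smallskip\emph{The manifold.}
The projection of $H$ to $W$ is a linear subspace. It equals $W$, because $Z/H$ has a finite invariant measure. Thus $K_1\times K_0$ acts transitively, and
\[
M=K_1\times(K_0/L),\qquad L=H\cap K_0 .
\]
The group $L$ is connected since $M$ is simply connected.

If $\frk_1=0$, then $\frk_0=[\frg,\frg]$, and $\Iso(M)_p$ acts on $\Tan_pM=\frk_0/\frl$ through $\Aut(\frk_0)$. So $\Iso(M)$ preserves a Riemannian metric and is compact. This argument is the one used in \cite{BGZ2}.

If $\frk_1\neq0$, then $\Iso(M)$ is non-compact by Theorem \ref{mthm:compactness}. The subalgebra $\frl$ is an ideal of $\frh$, and $\frh/\frl\cong W$. Hence $\frh/\frl$ is the graph of a homomorphism from the abelian Lie algebra $W$ to the Lie algebra of $\Nor_{K_0}(L)/L$. This homomorphism is injective on $V$, since $\frh\cap V=0$. This proves the inequality for the rank.

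\smallskip\emph{The converse.}
Let $K_0$, $K_1$ and $L$ be as in the statement, and put $d=\dim K_1$. The orthogonal complement of $\frl$ in its normalizer commutes with $\frl$. So there is an abelian subalgebra $\frt\subseteq\frk_0$ of dimension $d$ with $[\frt,\frl]=0$ and $\frt\cap\frl=0$. Choose a linear isomorphism $\sigma:V=\frk_1^*\to\frt$ and put
\[
G=(K_1\ltimes V)\times K_0,\qquad
H=\{(v,\exp(\sigma v)\,l)\mid v\in V,\ l\in L\}.
\]
For trivial $L$ this is the construction of \cite{BGZ2}. The subgroup $H$ is closed, and $G/H$ is diffeomorphic to $K_1\times(K_0/L)$. The Lie algebra $\frg$ is quadratic, with $\frj=V$ and $\frz=V\times\frk_0$. By Lemma \ref{lem:normal}, $G/H$ has an invariant metric. Since $\frj$ acts non-trivially, Lemma \ref{lem:quotient} shows that the isometry group is not compact.

\smallskip\emph{The dimension.}
The subalgebra $\frt$ acts faithfully on the semisimple Lie algebra $\frk_0$, and trivially on $\frl+\frt$. So it acts faithfully, by commuting skew maps, on the orthogonal complement of $\frl+\frt$. This complement therefore has dimension at least $2d$. Hence $\dim K_0/L\geq3d$, and $\dim M\geq4d\geq12$. Equality holds for $K_1=\mathrm{SU}(2)$, $K_0=\mathrm{SU}(2)^3$ and trivial $L$.
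\end{proof}

\appendix

\section{Two known cases}

We indicate how the classification specializes in the two situations where it was known.

\subsection{Solvable groups}

If $G$ is solvable, then $\frz$ is the center of $\frg$. So $\frh\subseteq\frz$ is an ideal, and it is zero for an almost effective action. The quotient $\frc$ is abelian, so every form on $\frc$ is invariant. By Theorem \ref{mthm:metrics}, $H$ is a lattice and the metric comes from a bi-invariant metric on $G$. This is the theorem of Baues and Globke \cite{BG}.

\subsection{Lorentzian spaces}

The ideal $\frq$ has no direct factor of compact type. Indeed, such a factor meets $\frj$ trivially by Lemma \ref{lem:quotient}. It therefore commutes with $\gs$ and lies in $\frz\cap\frq=\frw\subseteq\frj$, so it is zero.

If $M$ is Lorentzian, then $\frq$ has at most one negative square by Lemma \ref{lem:perturb}. By Medina's classification \cite{medina}, $\frq$ is zero, $\mathfrak{sl}_2(\RR)$, or an oscillator algebra. In the first case $\frg$ has compact type. In the second case $\frq=\frj$ and $\frh\subseteq\frc_0$, so the universal cover of $M$ is a metric product of $\widetilde{\mathrm{SL}}_2(\RR)$ and a Riemannian homogeneous space. In the third case $\frw$ is the center of $\frq$, and $\frh$ is the graph of a homomorphism into this center. These are the three types found by Zeghib \cite{zeghib}.

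\end{document}
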